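\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\FM}{\mathsf{FM}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Kb}{K^{\mathrm{b}}}
\newcommand{\uu}{{\underline{u}}}
\newcommand{\uw}{{\underline{w}}}
\newcommand{\ux}{{\underline{x}}}
\newcommand{\wT}{\widetilde{T}}
\newcommand{\wP}{\widetilde{P}}
\newcommand{\wD}{\widetilde{\Delta}}
\newcommand{\wN}{\widetilde{\nabla}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\can}{\mathsf{can}}
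\newcommand{\simto}{\overset{\sim}{\to}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Parabolic--singular Koszul duality]{Parabolic--singular Koszul duality for arbitrary Coxeter systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Makisumi's modular Koszul duality to every Coxeter system, every Cartan matrix over a commutative ring, and every pair of standard parabolic subgroups, finite or infinite. The main tool is an explicit matrix factorization built from the rank one Soergel bimodules of a realization and of its dual. It also yields a monoidal Koszul duality that does not depend on the type $H_3$ and interchange law hypotheses of Riche--Vay.
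\end{abstract}

\maketitle

\section{Introduction}

The principal block of the BGG category $\cO$ has two kinds of degeneration. One can make the central character singular, or one can require a parabolic subalgebra to act locally finitely. Beilinson--Ginzburg--Soergel~\cite{BGS} showed that the principal block is Koszul self-dual and that Koszul duality exchanges the two degenerations. Backelin~\cite{Bac} extended this to blocks that are both parabolic and singular.

Makisumi~\cite[Theorem~2.8]{Mak} recast the self-duality as a theorem about Soergel bimodules. His theorem applies to a finite Coxeter group, over a field of characteristic other than $2$, and to a realization that is reflection faithful along with its dual. We remove these hypotheses and allow both degenerations at once. In the language of Hecke categories, the two degenerations are the \emph{spherical} and the \emph{antispherical} condition.

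\begin{thm}\label{thm:intro}
Let $(W,S)$ be a Coxeter system with $S$ finite, let $(a_{st})$ be a Cartan matrix for it over a commutative ring $\bk$, and let $I,J\subset S$ be arbitrary. The mixed derived category that is antispherical for $I$ and spherical for $J$ is equivalent to the mixed derived category of the transposed Cartan matrix that is spherical for $I$ and antispherical for $J$. The equivalence preserves standard and costandard objects, and it exchanges parity and tilting objects.
\end{thm}

The precise statement is Theorem~\ref{thm:main}. A monoidal version is Theorem~\ref{thm:monoidal}.

\subsection{Method}
In~\cite{Mak}, Soergel's functor $\bV$ is represented by a projective cover, which exists because $W$ is finite. In~\cite{AMRW2,RV}, a functor is defined on the diagrammatic Hecke category of~\cite{EW} by checking its relations. We do neither. We write the free-monodromic tilting object of a simple reflection as a curved complex with two terms, one of which contains the dual Soergel bimodule. The functor $\bV$ is then induced by the quotient that kills every $B_s$. This quotient exists for all $W$, and it factors through every antispherical quotient. The only result about Hecke categories that we quote in the proofs is a rank two theorem of Abe~\cite{Abe2}.

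\subsection{Related work}
For Kac--Moody groups, Koszul duality is due to Bezrukavnikov--Yun~\cite{BY} in characteristic $0$ and to Achar--Makisumi--Riche--Williamson~\cite{AMRW1,AMRW2} with modular coefficients, following~\cite{AR} for reductive groups. These works include the case where one of $I,J$ is empty and the other generates a finite group. For affine Lie algebras in characteristic $0$, a duality of parabolic singular blocks is proved in~\cite{SVV}.

For general Coxeter groups, the closest result is that of Riche--Vay~\cite{RV}. They prove the case $I=J=\varnothing$ and its monoidal version over a field, for balanced and Demazure surjective realizations, under two further assumptions. One concerns the diagrammatic relation in type $H_3$, and they leave it open even for the geometric realization. The other is the interchange law for the convolution of~\cite{AMRW1}, which they verify for the main families of realizations. None of these assumptions is needed here. To our knowledge, Theorem~\ref{thm:intro} is also the first parabolic duality for general Coxeter groups, and the first for infinite parabolic subgroups even in the Kac--Moody case.

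Several ingredients come from elsewhere. We use Abe's model of the Hecke category~\cite{Abe1,Abe3}, which agrees with the diagrammatic one under the hypotheses of~\cite{Abe2}. Section~\ref{sec:prelim} reproves in our generality results of Abe~\cite{Abe1}, Rouquier~\cite{Rou} and Libedinsky--Williamson~\cite{LW1} (see also~\cite{ARV}), using Libedinsky's light leaves idea~\cite{Lib}. The Hom formula of Proposition~\ref{prop:standard} is known for antispherical categories~\cite{LW2,Haz} and for singular Soergel bimodules~\cite{Wil,Abe3}. Two-sided geometric categories appear in~\cite[Appendix~A]{ACR}. The behavior of tilting objects under pushforward goes back to Yun~\cite{Yun}. Curved complexes of Soergel bimodules were used by Gorsky--Hogancamp~\cite{GH}. According to~\cite{RV}, Hogancamp and Makisumi have announced a general proof of the interchange law. As we recall it, their approach also uses curved complexes, and we claim no priority for that point of view.

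\subsection{Contents}
The categories are defined and the main result is stated in~\S\ref{sec:main}. Rouquier complexes are treated in~\S\ref{sec:prelim}, and their images in the parabolic categories in~\S\ref{sec:quotients}. Tilting objects are constructed in~\S\ref{sec:wall}. The dualities are proved in~\S\ref{sec:koszul}.

\section{Background and main result}\label{sec:main}

\subsection{Background on Coxeter systems}\label{ss:coxeter}
Fix a Coxeter system $(W,S)$ with $S$ finite, and subsets $I,J\subset S$. Write $\ell$ for the length, $\le$ for the Bruhat order, and $m_{st}$ for the order of $st$. A subset of $W$ is \emph{closed} if it is a lower set for $\le$. An \emph{expression} is a word $\uw=s_1\cdots s_k$ in $S$. A \emph{subexpression} is a sequence $(e_i)\in\{0,1\}^k$, and its \emph{product} is $s_1^{e_1}\cdots s_k^{e_k}$.

Let ${}^IW$ and $W^J$ be the sets of minimal representatives of $W_I\backslash W$ and $W/W_J$. We use two standard facts.
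\begin{enumerate}
\item[(C1)] If $z\in W^J$ and $s\in S$, then $sz\in W^J$, or else $sz=zt>z$ for some $t\in J$. The mirror statement holds for ${}^IW$.
\item[(C2)] Each coset in $W_I\backslash W/W_J$ contains a unique $x\in{}^IW\cap W^J$. Each of its elements can be written as $uxv$ with $u\in W_I$, $v\in W_J$ and lengths adding. The group $W_I\cap xW_Jx^{-1}$ is generated by $I\cap xJx^{-1}$.
\end{enumerate}
Let $\Lambda$ be the set of $x\in{}^IW\cap W^J$ for which this group is trivial.

\subsection{Background on realizations}\label{ss:realizations}
Let $\bk$ be a commutative ring. For $m\ge3$, let $\Psi_m\in\Z[X]$ be the minimal polynomial of $4\cos^2(\pi/m)$. Following~\cite{Haz}, a \emph{Cartan matrix} is a matrix $(a_{st})_{s,t\in S}$ over $\bk$ with
\[
a_{ss}=2,\qquad a_{st}=0\ \text{ if }m_{st}=2,\qquad \Psi_{m_{st}}(a_{st}a_{ts})=0\ \text{ if }2<m_{st}<\infty .
\]
Over a domain this is equivalent to the vanishing of two-colored binomial coefficients that is assumed in~\cite{Abe2,RV}.

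A \emph{realization} is a finite free $\bk$-module $\fh$ with elements $\alpha_s^\vee\in\fh$ and $\alpha_s\in\fh^*$ such that $(\la\alpha_s^\vee,\alpha_t\ra)$ is a Cartan matrix. The usual formulas define actions of $W$ on $\fh$ and $\fh^*$; the verification in~\cite[\S1]{Haz} is a polynomial identity, valid over any ring. Put $R=\Sym(\fh^*)$ and $R^\vee=\Sym(\fh)$, with generators in degree $2$ and augmentation ideals $\fm$ and $\fm^\vee$.

We call $\fh$ \emph{nondegenerate} if no $\alpha_s\in R$ and no $\alpha_s^\vee\in R^\vee$ is a zero divisor. Every Cartan matrix has such a realization, namely
\begin{equation}\label{eq:universal}
\fh=\bk^S\oplus\bk^S,\qquad \alpha_s^\vee=(e_s,0),\qquad \alpha_t=\Bigl(\sum\nolimits_s a_{st}e_s^*,\ e_t^*\Bigr).
\end{equation}
From now on $\fh$ is nondegenerate. The categories in our main theorem depend only on the Cartan matrix (Remark~\ref{rmk:independence}), so this is no restriction.

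\subsection{Bott--Samelson bimodules}\label{ss:bimodules}
We shift gradings by $M\{n\}_i=M_{n+i}$ and write $\HOM(M,N)=\bigoplus_n\Hom(M,N\{n\})$. Let $Q$ be obtained from $R$ by inverting all $w(\alpha_s)$. In the twisted group ring $Q\rtimes W$, put $R_w=Rw$ and
\[
\partial_s=\alpha_s^{-1}(1-s)=(1+s)\alpha_s^{-1},\qquad B_s=(R\oplus R\partial_s)\{-1\}.
\]
Then $B_s$ is an $R$-bimodule and a subring, and $\partial_s^2=0$. Both $\{1,\partial_s\}$ and $\{s,\partial_s\}$ are bases of $B_s$, on either side. If $\alpha_s^\vee\colon\fh^*\to\bk$ is onto, then $f\otimes g\mapsto f\partial_sg$ identifies $R\otimes_{R^s}R\{1\}$ with $B_s$.

We write $\otimes_R$ as juxtaposition, and put $B_\uw=B_{s_1}\cdots B_{s_k}$ and $\partial_\uw=\partial_{s_1}\otimes\cdots\otimes\partial_{s_k}$. A \emph{Bott--Samelson bimodule} is a finite sum $Y$ of shifts of various $B_\uw$. The decompositions $Q\otimes_RB_s=Q\oplus Qs$ induce a decomposition
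\[
Y\subset Q\otimes_RY=\bigoplus\nolimits_{x\in W}Y^x,\qquad yf=x(f)y\quad(y\in Y^x,\ f\in R).
\]
For $A\subset W$, let $Y_A=Y\cap\bigoplus_{x\in A}Y^x$ be the set of elements \emph{supported} on $A$.

The \emph{spherical category} $\sH^J$ has the Bott--Samelson bimodules as objects. Its morphisms $X\to Y$ are the degree $0$ left $R$-linear maps that send each $X^x$ into $\bigoplus_{v\in W_J}Y^{xv}$. For $J=\varnothing$ these are bimodule maps, and $\sH:=\sH^\varnothing$ is the monoidal Hecke category. It acts on $\sH^J$ on the left.

\subsection{The mixed derived categories}
Let $\sP_{I,J}$ be the quotient of $\sH^J$ by the ideal generated by $\fm\HOM(X,Y)$ and by the identities of the objects $B_sZ$ with $s\in I$. Put $\sD_{I,J}=\Kb\sP_{I,J}$. This category has the shifts $\{n\}$ and $[n]$, and the \emph{twist} $\la n\ra=[n]\{-n\}$.

On the dual side, form bimodules $B_\uw^\vee$ from $R^\vee$ and the $\alpha_s^\vee$. Let ${}^I\sH^\vee$ be the category of degree $0$ \emph{right} $R^\vee$-linear maps that send $X^x$ into $\bigoplus_{u\in W_I}Y^{ux}$, and put $\sH^\vee={}^\varnothing\sH^\vee$. Let $\sP^\vee_{I,J}$ be the quotient of ${}^I\sH^\vee$ by $\HOM(X,Y)\fm^\vee$ and by the objects $ZB_t^\vee$ with $t\in J$. Put $\sD^\vee_{I,J}=\Kb\sP^\vee_{I,J}$.

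The antiautomorphism of $Q\rtimes W$ that fixes $Q$ and sends each $s$ to $-s$ fixes $\partial_s$. It reverses expressions, and in the same way $\sP^\vee_{I,J}$ is identified with the category $\sP_{J,I}$ of the dual realization. Thus every statement has a \emph{mirror image}.

Let $\eta\colon R\{-1\}\to B_s$ be the inclusion, and define $\varepsilon\colon B_s\to R\{1\}$ by $\varepsilon(a+bs)=\alpha_sa$ for $a,b\in Q$. The \emph{standard} and \emph{costandard} objects are the Rouquier complexes
\[
\Delta_s=[B_s\xrightarrow{\varepsilon}R\{1\}],\quad \nabla_s=[R\{-1\}\xrightarrow{\eta}B_s],\quad \Delta_w=\Delta_{s_1}\cdots\Delta_{s_k},\quad \nabla_w=\nabla_{s_1}\cdots\nabla_{s_k},
\]
where $B_s$ is in degree $0$ and $\uw=s_1\cdots s_k$ is a reduced expression of $w$ (see Proposition~\ref{prop:rouquier}). Let $\can_w$ be the evident composite $\Delta_w\to B_\uw\to\nabla_w$.

An object is \emph{filtered by} a family of objects if it is an iterated extension of them. An object of $\sD_{I,J}$ is \emph{tilting} if it is filtered by twists of the $\Delta_x$, $x\in\Lambda$, and also by twists of the $\nabla_x$, $x\in\Lambda$. In~\S\ref{sec:wall} we attach a tilting object $T_\uw$ to each expression.

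If $\bk$ is a field, the idempotent completion of $\sD_{I,J}$ is Krull--Schmidt. For a reduced expression $\ux$ of $x\in\Lambda$, each of $B_\ux$ and $T_\ux$ then has a unique indecomposable summand outside the thick subcategory generated by the shifted $B_\uw$ with $\uw$ shorter than $\ux$ (see~\S\ref{ss:proof}). These summands are the indecomposable parity object $\cE_x$ and the indecomposable tilting object $\cT_x$.

\subsection{Statements}
\begin{thm}\label{thm:main}
For all $I,J\subset S$ there is a triangulated equivalence
\[
\kappa\colon\sD_{I,J}\simto\sD^\vee_{I,J}
\]
with $\kappa\circ\la1\ra\cong\{1\}\circ\kappa$ and $\kappa\circ\{1\}\cong\la1\ra\circ\kappa$, such that
\[
\kappa(\Delta_x)\cong\Delta_x^\vee,\qquad \kappa(\nabla_x)\cong\nabla_x^\vee,\qquad \kappa(T_\uw)\cong B_\uw^\vee
\]
and $\kappa(B_\uw)$ is tilting, for all $x\in\Lambda$ and all expressions $\uw$. If $\bk$ is a field, the induced equivalence of idempotent completions satisfies $\kappa(\cT_x)\cong\cE_x^\vee$ and $\kappa(\cE_x)\cong\cT_x^\vee$.
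\end{thm}

Over a field, it follows that $\dim\Hom(\cT_x,\nabla_y\la n\ra)=\dim\Hom(\cE^\vee_x,\nabla^\vee_y\{n\})$. So tilting multiplicities in every $\sD_{I,J}$ are given by the canonical basis of the dual category. We do not address the Koszulity of the underlying algebras, which requires Soergel's conjecture for these categories.

\begin{rmk}
The theorem of~\cite{Mak} is a special case with $I=J=\varnothing$. Suppose that $W$ acts faithfully over a field and that $2<m=m_{st}<\infty$. The eigenvalues of $st$ are $1$ and $\zeta^{\pm1}$, where $a_{st}a_{ts}=2+\zeta+\zeta^{-1}$, and $m$ is the order of $\zeta$ times a power of the characteristic exponent. Hence $\zeta$ is a root of the $m$th cyclotomic polynomial and $\Psi_m(a_{st}a_{ts})=0$. Faithfulness also forces bimodule maps to preserve the $Y^x$. By~\cite[Proposition~3.2]{Mak}, the Karoubi envelope of $\sP_{\varnothing,\varnothing}$ is then the category of Soergel modules used there.
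\end{rmk}

\subsection{Structure of the proof}
The goal is to identify the additive category generated by the $T_\uw$ with $\sP^\vee_{I,J}$. For $J=\varnothing$ we deform $T_\uw$ over $R^\vee$ and apply $\bV$. For general $J$ we show that passing from $\sD_{I,\varnothing}$ to $\sD_{I,J}$ is surjective on morphisms between these objects, and we compare ranks.

\section{Preliminaries}\label{sec:prelim}

In this section and the next, the coroots are allowed to be zero divisors.

\subsection{Rank one}\label{ss:rank-one}
Fix $s$, and write $\alpha=\alpha_s$ and $\partial=\partial_s$. Let $\eta'$ be the inclusion of $R_s$ in $B_s$, and let $\varepsilon'(a+bs)=\alpha bs$. There are exact sequences of bimodules
\begin{equation}\label{eq:ses}
\begin{gathered}
0\to R\{-1\}\xrightarrow{\eta}B_s\xrightarrow{\varepsilon'}R_s\{1\}\to0,\\
0\to R_s\{-1\}\xrightarrow{\eta'}B_s\xrightarrow{\varepsilon}R\{1\}\to0 .
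\end{gathered}
\end{equation}
Let $\mu\colon B_sB_s\to B_s\{-1\}$ be the multiplication, and put
\[
c=1\otimes\partial+\partial\otimes s=\alpha^{-1}\otimes1+s\alpha^{-1}\otimes s .
\]
The second expression shows that $\varepsilon\mu$ and $1\mapsto c$ make $B_s$ self-dual in $\sH$. It also shows that $b\mapsto bc$ is a morphism $B_s\to B_sB_s\{-1\}$ of $\sH$. This morphism sends $\partial$ to $\partial\otimes\partial$.

The map $(\mu,\varepsilon\otimes1)$ sends $1\otimes b+\partial\otimes b'$ to $(b+\partial b',\alpha b+b')$. It is invertible because $1-\alpha\partial=s$. Therefore $\mu$ induces a homotopy equivalence
\begin{equation}\label{eq:absorb}
\Delta_sB_s\to B_s\{-1\}.
\end{equation}
It follows that $\Delta_s\nabla_s$ is the cone of the projection $\Delta_s\{-1\}\to B_s\{-1\}$, which is $R$. With the mirror image, this shows that $\Delta_s$ and $\nabla_s$ are mutually inverse in $\Kb\sH$.

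\subsection{Rank two}
\begin{lem}\label{lem:rex}
If $\uu$ and $\uw$ are reduced expressions of the same element, then some morphism $B_\uu\to B_\uw$ of $\sH$ sends $\partial_\uu$ to $\partial_\uw$.
\end{lem}
\begin{proof}
By Matsumoto's theorem we may assume that $\uu=st\cdots$ and $\uw=ts\cdots$ have length $m=m_{st}$. Abe~\cite[Theorem~1.2]{Abe2} proves this case under three assumptions: $\bk$ is a domain, the simple roots and coroots are surjective linear forms, and the two-colored binomial coefficients $\genfrac{[}{]}{0pt}{}{m}{k}$ vanish for $0<k<m$. These hold for the realization~\eqref{eq:universal} of $\la s,t\ra$ over the domain $\bk_0=\Z[a_{st},a_{ts}]/(\Psi_m(a_{st}a_{ts}))$, or over $\bk_0=\Z$ if $m=2$.

Write the resulting morphism as a matrix in the left bases $\{1,\partial\}^{\otimes m}$. Specialize its entries to $R$ by the ring map that extends $\bk_0\to\bk$, sends $\alpha_s,\alpha_t$ to $\alpha_s,\alpha_t$, and kills two further basis vectors. The matrices of the projections to the summands $B_\uu^x$ and $B_\uw^x$ involve only roots and their inverses, so they specialize to the corresponding matrices for $\fh$. Hence the specialized matrix is a morphism of $\sH$.
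\end{proof}

\subsection{Support filtrations}
For $Y\in\sH$ and a reduced expression $\uw$ of $w$, put
\[
Y(w)=\{f(\partial_\uw): f\in\HOM_\sH(B_\uw,Y)\}\subset Y_{\le w}.
\]
By Lemma~\ref{lem:rex}, this subbimodule depends only on $w$. Let $\Gamma_w(Y)$ be its image in $Y^w$. Note that $\Gamma_e(Y)=\HOM(R,Y)$.

\begin{lem}\label{lem:support}
\begin{enumerate}
\item If $A$ is closed, then $Y_A=\sum_{w\in A}Y(w)$. In particular, $Y_A/Y_{A\smallsetminus\{w\}}=\Gamma_w(Y)$ if $w$ is maximal in $A$.
\item If $x<sx$, there is an exact sequence $0\to\Gamma_x(Y)\to N\to\Gamma_{sx}(Y)\to0$ of right $R$-modules with $\Gamma_x(B_sY)\cong N\{-1\}$ and $\Gamma_{sx}(B_sY)\cong N\{1\}$, all natural in $Y$. Under the first isomorphism, $\eta$ induces the inclusion of $\Gamma_x(Y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is clear for $Y=R$. We assume it for $Y$, and prove (2) for $Y$ and (1) for $B_sY$. List $W$ as $x_1,sx_1,x_2,sx_2,\dots$ with $x_i<sx_i$ and $\ell(x_i)$ nondecreasing. Every initial segment is closed. Fix $x=x_i$, let $A$ be the set of elements that precede it, and put $A'=A\cup\{x,sx\}$ and $N=Y_{A'}/Y_A\subset Y^x\oplus Y^{sx}$. The exact sequence in (2) follows from (1). Since $A$ and $A'$ are stable under $s$,
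\[
(B_sY)_{A'}/(B_sY)_A=B_s\otimes_RN=(1\otimes N)\oplus(\partial\otimes N).
\]

Let $\ux$ be a reduced expression of $x$. By (1), $N$ is spanned by the classes of elements $n=f(\partial_\ux)$ and $n'=f'(\partial\otimes\partial_\ux)$, where $f\in\HOM(B_\ux,Y)$ and $f'\in\HOM(B_sB_\ux,Y)$. The elements
\[
\partial\otimes n=(1\otimes f)(\partial\otimes\partial_\ux),\qquad \partial\otimes n'=(1\otimes f')(\partial c\otimes\partial_\ux)
\]
lie in $(B_sY)(sx)$. The elements
\[
1\otimes n,\qquad (1\otimes f')(c\otimes\partial_\ux)=1\otimes n'+\partial\otimes f'(s\otimes\partial_\ux)
\]
lie in $(B_sY)(x)$. So $B_s\otimes_RN=K+\partial\otimes N$, where $K$ is the image of $(B_sY)(x)$.

The $sx$-component vanishes on $K$. On $\partial\otimes N$ it is injective: if $n$ has components $n_x$ and $n_{sx}$, then the $sx$-component of $\partial\otimes n$ is $1\otimes\alpha^{-1}n_{sx}+s\otimes\alpha^{-1}n_x$. Hence the sum is direct, and
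\[
\Gamma_{sx}(B_sY)\cong\partial\otimes N,\qquad \Gamma_x(B_sY)=K\cong(B_s\otimes_RN)/(\partial\otimes N).
\]
This proves (2). It also shows that if $w$ is the last element of the list in the support of $y\in B_sY$, then $y$ has the same $w$-component as some element of $(B_sY)(w)$. Subtracting that element and inducting on $w$ proves (1) for $B_sY$.
\end{proof}

\subsection{Rouquier complexes}
We write $\HOM^\bullet$ for graded Hom complexes.

\begin{prop}\label{prop:rouquier}
The following hold in $\Kb\sH$.
\begin{enumerate}
\item There is a natural isomorphism $\HOM(\Delta_w,C)\cong H^0\Gamma_w(C)\{-\ell(w)\}$. Up to isomorphism, $\Delta_w$ and $\nabla_w$ depend only on $w$.
\item The complex $\HOM^\bullet(\Delta_x,\nabla_y)$ is acyclic if $x\neq y$. If $x=y$, its cohomology is the free $R$-module generated by $\can_x$.
\item If $sx=xt>x$ with $s,t\in S$, then $B_s\Delta_x\cong\Delta_xB_t$ and $B_s\nabla_x\cong\nabla_xB_t$.
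\end{enumerate}
\end{prop}
\begin{proof}
(1) For $x<sx$, Lemma~\ref{lem:support}(2) gives a natural quasi-isomorphism
\begin{equation}\label{eq:step}
\Gamma_x(\nabla_sC)\to\Gamma_{sx}(C)\{-1\}.
\end{equation}
Iterating, we obtain a quasi-isomorphism $\Gamma_e(\nabla_{s_k}\cdots\nabla_{s_1}C)\to\Gamma_w(C)\{-k\}$, whose source computes $\HOM(\Delta_{s_1}\cdots\Delta_{s_k},C)$. By Yoneda's lemma $\Delta_w$ depends only on $w$. So does $\nabla_w$, the inverse of $\Delta_{w^{-1}}$.

(2) We show by induction on $\ell(y)$ that $\Gamma_x(\nabla_y)$ is acyclic for $x\ne y$. Let $y=sy'>y'$. If $x=y'$, use~\eqref{eq:step}. Otherwise $\Gamma_x$ and $\Gamma_{sx}$ of $\nabla_{y'}$ are acyclic. Then $\Gamma_x(B_s\nabla_{y'})$ is acyclic by Lemma~\ref{lem:support}(2), and hence so is $\Gamma_x(\nabla_y)$.

The cone of $\can_x$ is built from Bott--Samelson bimodules of length less than $\ell(x)$, and $\Gamma_x$ kills these. So $\can_x$ identifies the cohomology of $\HOM^\bullet(\Delta_x,\nabla_x)$ with that of $\HOM^\bullet(\Delta_x,\Delta_x)$. The latter is $R$ because $\Delta_x$ is invertible.

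(3) The $\bk$-module $\Hom(R\{1\}[-1],\Delta_s)$ is free of rank one, and $B_s$ is the cone of a generator $\theta_s$. As $\Delta_x$ is invertible, each of $\theta_s\otimes1$ and $1\otimes\theta_t$ is a basis of $\Hom(\Delta_x\{1\}[-1],\Delta_{sx})$. Their cones are therefore isomorphic. For the second isomorphism, apply the first to $x^{-1}$ and multiply by $\nabla_x$ on both sides.
\end{proof}

From the triangles $\Delta_s\to B_s\to R\{1\}$ and $R\{-1\}\to B_s\to\nabla_s$ we obtain:
\begin{equation}\label{eq:branch}
\Delta_zB_s\text{ is filtered by one shift of }\Delta_z\text{ and one shift of }\Delta_{zs}.
\end{equation}
Here a shift means some $\{n\}$, and the same holds with $\nabla$ in place of $\Delta$. So every object of $\sH$ is filtered by shifts of standard objects, and also by shifts of costandard objects. By (2), the graded Homs of $\sH$ are free left $R$-modules.

\section{Parabolic quotients}\label{sec:quotients}

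\subsection{Statement}
Call a subexpression of $\uw$ \emph{left admissible} if $s_1^{e_1}\cdots s_{i-1}^{e_{i-1}}s_i\in{}^IW$ for all $i$. Call it \emph{right admissible} if $s_is_{i+1}^{e_{i+1}}\cdots s_k^{e_k}\in W^J$ for all $i$. For $x\in\Lambda$, let $p_\uw^x$ and $q_\uw^x$ count the left and the right admissible subexpressions with product in $W_IxW_J$.

\begin{prop}\label{prop:standard}
The following hold in $\sD_{I,J}$.
\begin{enumerate}
\item If $w=uxv$ as in \textup{(C2)}, then $\Delta_w\cong\Delta_x\la-\ell(u)\ra\{-\ell(v)\}$ and $\nabla_w\cong\nabla_x\la\ell(u)\ra\{\ell(v)\}$. Both are zero if $x\notin\Lambda$.
\item For $x,y\in\Lambda$, the module $\Hom(\Delta_x,\nabla_y\{a\}\la b\ra)$ is free with basis $\can_x$ if $x=y$ and $a=b=0$, and is zero otherwise.
\item The object $B_\uw$ is filtered by shifts of the $\Delta_x$, $x\in\Lambda$, and also by shifts of the $\nabla_x$. The $\bk$-module $\HOM(B_\uu,B_\uw)$ is free of rank $\sum_{x\in\Lambda}p_\uu^xp_\uw^x$.
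\end{enumerate}
\end{prop}
The mirror image of (3) says that $\HOM_{\sP^\vee_{I,J}}(B^\vee_\uu,B^\vee_\uw)$ is free of rank $\sum_x q_\uu^xq_\uw^x$.

\subsection{The spherical category}
\begin{lem}\label{lem:spherical}
The following hold in $\Kb\sH^J$.
\begin{enumerate}
\item If $v\in W_J$ and $\ell(zv)=\ell(z)+\ell(v)$, then $\Delta_{zv}\cong\Delta_z\{-\ell(v)\}$ and $\nabla_{zv}\cong\nabla_z\{\ell(v)\}$.
\item If $sz=zt>z$ with $s\in S$ and $t\in J$, then $\Delta_z$ is a summand of $B_s\Delta_z\{1\}$, and $\nabla_z$ is a summand of $B_s\nabla_z\{1\}$.
\item The complex $\HOM^\bullet(\Delta_z,\nabla_y)$ is acyclic if $zW_J\ne yW_J$. If $z=y\in W^J$, its cohomology is the free $R$-module generated by $\can_z$.
\end{enumerate}
\end{lem}
\begin{proof}
For $t\in J$, all left linear maps between $R$ and $B_t$ are morphisms of $\sH^J$. So~\eqref{eq:ses} gives $B_t\cong R\{1\}\oplus R\{-1\}$, $\Delta_t\cong R\{-1\}$ and $\nabla_t\cong R\{1\}$. This implies (1), and with Proposition~\ref{prop:rouquier}(3) it implies (2).

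For (3) we may assume $z,y\in W^J$. Put $C=\nabla_{z^{-1}}\nabla_y$. The complex in question is homotopy equivalent to $\HOM^\bullet_{\sH^J}(R,C)=C_{W_J}$. As $W_J$ is closed, this has a finite filtration with subquotients $\Gamma_v(C)$, $v\in W_J$. Up to shift, $\Gamma_v(C)$ computes $\HOM^\bullet_\sH(\Delta_{zv},\nabla_y)$, so it is acyclic for $v\ne e$. Hence $\HOM^\bullet_\sH(\Delta_z,\nabla_y)\to\HOM^\bullet_{\sH^J}(\Delta_z,\nabla_y)$ is a quasi-isomorphism.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:standard}}
For $s\in I$ and $C\in\Kb\sH^J$, the complex $B_sC$ vanishes in $\sD_{I,J}$. So there $\Delta_sC\cong C\la-1\ra$ and $\nabla_sC\cong C\la1\ra$. Part (1) now follows from (C2) and Lemma~\ref{lem:spherical}(1),(2).

For the other parts we derive the quotient by the $B_s$, and then show that this changes nothing. Let $\sH_I\subset\sH$ be the full subcategory generated by expressions in $I$. The graded $\bk$-linear contravariant functors from $\sH_I$ to graded $\bk$-modules form an abelian category. The functors $h_Z=\HOM(-,Z)$ are projective generators of it. Consider the right exact functor
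\[
E(F)=F(R)\Big/\Bigl(\fm F(R)+\sum\nolimits_{s\in I}\eta^*F(B_s)\Bigr).
\]
For complexes $X,Y$ in $\sH^J$, put $F_{X,Y}(A)=\HOM^\bullet_{\sH^J}(AX,Y)$. Any $f\colon X\to B_sZ$ factors through $\eta\otimes1\colon X\to B_sX\{1\}$, since $f=(\mu\otimes1)(1\otimes f)(\eta\otimes1)$. Therefore
\[
E(F_{X,Y})=\HOM^\bullet_{\sP_{I,J}}(X,Y).
\]
Likewise $E(h_{B_\uw})=0$ for nonempty $\uw$, and $E(h_R)=\bk$. Let $\bL(X,Y)$ be the value of the left derived functor of $E$ on $F_{X,Y}$. It is exact in $X,Y\in\Kb\sH^J$, and it maps naturally to $E(F_{X,Y})$.

\subsubsection*{Step 1: $\bL(B_sX,Y)=\bL(X,B_sY)=0$ for $s\in I$}
The exact functor $F\mapsto F(-\otimes B_s)$ sends $h_Z$ to the projective $h_{ZB_s}$, which $E$ kills. So the derived functor of $E$ vanishes on all its values, and in particular on $F_{B_sX,Y}$. For $F_{X,B_sY}\cong F_{X,Y}(B_s\otimes-)$ the argument is the same.

\subsubsection*{Step 2: $\bL(\Delta_x,\nabla_y)$ for $x,y\in{}^IW\cap W^J$}
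If $x$ or $y$ is not in $\Lambda$, this is zero by (C2), Lemma~\ref{lem:spherical}(2) and Step~1. Let $x,y\in\Lambda$. By~\eqref{eq:branch}, the shifts of the $\Delta_u$, $u\in W_I$, generate $\Kb\sH_I$, and we have $\Delta_u\Delta_x\cong\Delta_{ux}$. If $x\neq y$, then $uxW_J\ne yW_J$ for all $u\in W_I$, so $F_{\Delta_x,\nabla_y}$ is acyclic by Lemma~\ref{lem:spherical}(3).

If $x=y$, we claim that the map $h_R\to F_{\Delta_x,\nabla_x}$ given by $f\mapsto f\otimes\can_x$ is a quasi-isomorphism. It suffices to evaluate on $\Delta_u$. For $u=e$, use Lemma~\ref{lem:spherical}(3). For $u\ne e$ both sides are acyclic, because $uxW_J\neq xW_J$. Hence $\bL(\Delta_x,\nabla_x)=\bk$, generated by $\can_x$.

\subsubsection*{Step 3: conclusion}
Let $z\in{}^IW$ and $t\in S$. If $zt\in{}^IW$, we filter $\Delta_zB_t$ by~\eqref{eq:branch}. Otherwise $\Delta_zB_t\cong B_s\Delta_z$ for some $s\in I$, by (C1) and Proposition~\ref{prop:rouquier}(3). By induction, $B_\uw$ is filtered in $\Kb\sH$ by objects $B_sC$ with $s\in I$, together with one shift of $\Delta_z$ for each left admissible subexpression with product $z$. Such a $z$ lies in ${}^IW$, so it has the form $xv$ in (C2). Thus $\Delta_z$ is a shift of $\Delta_x$ in $\Kb\sH^J$. All of this holds for $\nabla$ as well.

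By Steps 1 and 2, $\bL(B_\uu,B_\uw)$ is concentrated in cohomological degree $0$ and is free of rank $\sum_xp_\uu^xp_\uw^x$. So $\bL(X,Y)\to E(F_{X,Y})$ is a quasi-isomorphism for $X,Y\in\sH^J$, and hence for all bounded complexes. This proves (2) and (3).\qed

\begin{rmk}\label{rmk:independence}
Let $\fh_0$ be the realization with the same Cartan matrix whose simple roots form a basis of $\fh_0^*$. Extension of scalars along $\Sym(\fh_0^*)\to R$ gives a functor between the two categories $\sP_{I,J}$. It preserves $B_\uw$, $\Delta_x$, $\nabla_x$ and $\can_x$, so it is an equivalence by Proposition~\ref{prop:standard}. Thus $\sP_{I,J}$ depends only on the Cartan matrix.
\end{rmk}

\section{Wall-crossing}\label{sec:wall}

\subsection{Idea}
The tilting object of a simple reflection is $R\{-1\}\to B_s\to R\{1\}$, which is a complex only modulo $\fm$. In~\cite{Mak}, the failure of $d^2=0$ defines a monodromy action of $R^\vee$, and this is used to correct tensor products. We make the action part of the object from the start. The two outer terms then merge into a copy of $B_s^\vee$, and tensor products need no correction.

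\subsection{Statement}
\begin{prop}\label{prop:tilting}
There are complexes $T_\uw\in\sD_{\varnothing,\varnothing}$, indexed by expressions, with the following properties.
\begin{enumerate}
\item $T_\uw$ is filtered by one twist of $\Delta_z$ for each subexpression with product $z$. If $\uw$ is reduced, the first term is $\Delta_w$.
\item $T_\uw$ is also filtered by one twist of $\Delta_z$ for each right admissible subexpression with product $z$, together with objects that are filtered by twists of standard objects and vanish in $\sD_{\varnothing,J}$.
\end{enumerate}
The same holds for costandard objects, with $\nabla_w$ as the last term in \textup{(1)}.
\end{prop}
Here the first term maps to $T_\uw$, and $T_\uw$ maps to the last term. In (2) we have $z\in W^J$. So by Proposition~\ref{prop:standard}(1), the image of $T_\uw$ in $\sD_{I,J}$ is tilting, with $q_\uw^x$ twists of $\Delta_x$ in one filtration and $q_\uw^x$ twists of $\nabla_x$ in the other.

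\subsection{Curved complexes}
Consider finite formal sums $C=\bigoplus X_i\boxtimes M_i$, where $X_i\in\sH$ and $M_i$ is a graded $R^\vee$-bimodule that is graded free on each side. Morphisms are matrices with entries in $\HOM(X,X')\otimes_\bk\HOM(M,M')$. They have a bidegree $(a,b)$, given by the two tensor factors. Choose dual bases $(\xi_i)$ of $\fh^*$ and $(\xi_i^\vee)$ of $\fh$. Let $\Theta^l$ and $\Theta^r$ be the left and the right action of $\sum_i\xi_i\otimes\xi_i^\vee$. Both commute with all morphisms.

Let $\sM$ be the dg category of pairs $(C,d)$, where $d$ has bidegree $(1,1)$ and $d^2=\Theta^l-\Theta^r$. The differential on morphisms is $f\mapsto df-(-1)^bfd$. Put
\[
(X\boxtimes M)\star(X'\boxtimes M')=XX'\boxtimes(M\otimes_{R^\vee}M').
\]
We tensor morphisms using the Koszul sign rule for the grading of the second factors, and give $C\star C'$ the differential $d\star1+1\star d'$. The two middle curvature terms cancel. So $\sM$ is a monoidal dg category, with unit $\one=R\boxtimes R^\vee$.

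Define a dg category $\sF_I$ in the same way, but with $X_i\in\sP_{I,\varnothing}$, with $M_i$ a finite graded free right $R^\vee$-module, and with $d^2=-\Theta^r$. An object of $\sM$ whose second factors have finite rank defines an object of $\sF_I$. Such objects also act on $\sF_I$ on the right.

The \emph{reduction} of $C\in\sF_I$ is $\overline C=C\otimes_{R^\vee}\bk$. Reading $X\boxtimes\bk\{n\}$ as $X\la n\ra$, we view it as a bounded complex in $\sP_{I,\varnothing}$. Morphisms of bidegree $(a,b)$ then become morphisms $\overline C\to\overline{C'}\{a\}\la b\ra$.

\begin{lem}\label{lem:reduction}
Let $N$ be a Hom complex in $\sF_I$, and let $\overline N=N\otimes_{R^\vee}\bk$ be the Hom complex between the reductions.
\begin{enumerate}
\item If $\overline N$ is acyclic, so is $N$. An $R^\vee$-linear map between such complexes, possibly for different $I$, is a quasi-isomorphism if its reduction is.
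\item If $H(\overline N)$ is concentrated in $a=0$, then $H(N)\otimes_{R^\vee}\bk\cong H(\overline N)$.
\end{enumerate}
\end{lem}
\begin{proof}
The $\fm^\vee$-adic filtration of $N$ is finite in each bidegree, and its spectral sequence starts from $H(\overline N)\otimes_\bk R^\vee$. This gives (1). In (2) the spectral sequence degenerates, because $R^\vee$ lies in $a=0$ and the differentials raise $a$ by one.
\end{proof}

\subsection{Construction of $T_\uw$}\label{ss:construction}
Write $\check\eta,\check\eta',\check\varepsilon,\check\varepsilon'$ for the maps~\eqref{eq:ses} of the dual realization. Define
\[
\wT_s=(B_s\boxtimes R_s^\vee)\oplus(R\boxtimes B_s^\vee),\qquad d=\varepsilon\otimes\check\eta'+\eta\otimes\check\varepsilon' .
\]

\begin{lem}\label{lem:Ts}
The pair $(\wT_s,d)$ is an object of $\sM$. It is self-dual, with closed evaluation and coevaluation. On $R\boxtimes B_s^\vee$ these are given by the self-duality of $B_s^\vee$ from~\S\ref{ss:rank-one}.
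\end{lem}
\begin{proof}
For $\lambda\in\fh^*$, let $\lambda^l$ and $\lambda^r$ be its left and right actions on $B_s$. Checking on $Q$ and on $Qs$ gives
\[
\lambda^l-s(\lambda)^r=\la\alpha_s^\vee,\lambda\ra\,\eta\varepsilon,\qquad \lambda^l-\lambda^r=\la\alpha_s^\vee,\lambda\ra\,\eta'\varepsilon' .
\]
By the first identity, $\Theta^l-\Theta^r$ acts on $B_s\boxtimes R_s^\vee$ as $\eta\varepsilon\otimes\alpha_s^\vee$, with $\alpha_s^\vee$ acting on the left. By the second identity for $B_s^\vee$, it acts on $R\boxtimes B_s^\vee$ as $\alpha_s\otimes\check\eta'\check\varepsilon'$. In both cases this is $d^2$.

Pair the first summand with itself by $\varepsilon\mu$ and the multiplication $R_s^\vee\otimes R_s^\vee\to R^\vee$. Pair the second summand with itself by $\check\varepsilon\mu$, and let the two summands be orthogonal. This is a duality of the underlying graded objects. For $b\in B_s^\vee$ we have
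\[
\check\varepsilon(sb)=-s\,\check\varepsilon'(b),\qquad \check\varepsilon(bs)=\check\varepsilon'(b)\,s .
\]
Since $R_s^\vee$ is even and $B_s^\vee$ is odd, these identities say that the evaluation is closed. Differentiating a zigzag identity shows that the coevaluation is closed too.
\end{proof}

Put $\wT_\uw=\wT_{s_1}\star\cdots\star\wT_{s_k}$, and let $T_\uw$ be the reduction of its image in $\sF_\varnothing$.

Applying~\eqref{eq:ses} to the factor $B_s^\vee$ gives two exact sequences in $\sM$:
\begin{equation}\label{eq:Tses}
0\to\one\la-1\ra\to\wT_s\to\wN_s\to0,\qquad 0\to\wD_s\to\wT_s\to\one\la1\ra\to0 .
\end{equation}
Here $\la n\ra$ shifts the second factors by $\{n\}$, and exactness refers to the second factors. The sequences split as sequences of left or of right $R^\vee$-modules, so they stay exact under $\star$ and under reduction. The second factors of $\wD_s$ and $\wN_s$ are shifts of $R_s^\vee$, and their reductions are $\Delta_s$ and $\nabla_s$.

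Let $\wP$ be a $\star$-product of objects $\wD_s$, $\wN_s$ and $\one\la n\ra$. Its second factors are shifts of a single $R_z^\vee$, and we say that $\wP$ has \emph{type} $z$. Its reduction $P$ is a complex already in $\sH$, namely the corresponding product of Rouquier complexes. The reduction of $\wT_\uw\star\wP$ is $T_\uw P$.

\begin{lem}\label{lem:kill}
The complex $T_{\uw s}B_s$ is contractible in $\sP_{\varnothing,\varnothing}$.
\end{lem}
\begin{proof}
By the second sequence in~\eqref{eq:Tses}, $T_{\uw s}$ is the cone of a map $\phi\colon T_\uw\{-1\}\to T_\uw\Delta_s$. Since $\check\varepsilon'(\partial_s)=-s$, the component of $\phi$ in $T_\uw B_s$ is $\pm1\otimes\eta$ in each degree. Compose $\phi\otimes B_s$ with the homotopy equivalence $T_\uw\Delta_sB_s\to T_\uw B_s\{-1\}$ from~\eqref{eq:absorb}. The result is $\pm1$ in each degree, so $\phi\otimes B_s$ is a homotopy equivalence.
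\end{proof}

\subsection{Proof of Proposition~\ref{prop:tilting}}\label{ss:tilting-proof}
We filter $\wT_\uw$ one letter at a time, from right to left. Suppose we have reached a subquotient
\[
\wT_{s_1\cdots s_i}\star\wP,
\]
where $\wP$ has type $z$ and $P$ is a twist of $\Delta_z$ in $\Kb\sH$. Write $s=s_i$. Filter the factor $\wT_s$ by the second sequence in~\eqref{eq:Tses} if $sz>z$, and by the first if $sz<z$. In the latter case $\nabla_s\Delta_z\cong\Delta_{sz}$. So we obtain two subquotients of the same form, of types $z$ and $sz$. Continuing to the end proves (1). For costandard objects, use the first sequence if $sz>z$ and the second if $sz<z$.

For (2), run the same process, but stop at a subquotient as soon as $sz\notin W^J$. The subquotients that reach the end correspond to the right admissible subexpressions. A stopped subquotient has reduction $T_{s_1\cdots s_i}P$. This is filtered by twists of standard objects, as we see by resuming the process. By (C1) and Lemma~\ref{lem:spherical}(2), $P$ is a summand of $B_sP\{1\}$ in $\Kb\sH^J$. Tensor product gives a functor $\sD_{\varnothing,\varnothing}\times\Kb\sH^J\to\sD_{\varnothing,J}$. Hence in $\sD_{\varnothing,J}$ the object $T_{s_1\cdots s_i}P$ is a summand of $T_{s_1\cdots s_i}B_sP\{1\}$, which is zero by Lemma~\ref{lem:kill}. The costandard case is the same.\qed

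\section{Koszul duality}\label{sec:koszul}

\subsection{The functor $\bV$}
In $\sP_{S,\varnothing}$, every $B_\uw$ with $\uw$ nonempty is zero, and $\HOM(R,R)=\bk$. So $\sF_S$ consists of complexes of right $R^\vee$-modules. Let
\[
\bV\colon\sF_I\to\sF_S
\]
be the quotient functor. It commutes with the right action of the $\wT_s$. We have $\bV(\wT_\uw)=B_\uw^\vee$, placed in $a=0$ and with zero differential.

\begin{prop}\label{prop:V}
The functor $\bV$ identifies the cohomology of $\HOM_{\sF_I}(\wT_\uu,\wT_\uw)$ with the submodule $\HOM_{{}^I\sH^\vee}(B_\uu^\vee,B_\uw^\vee)$ of the module of all right $R^\vee$-linear maps.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:Ts} we can move the letters of $\uu$, one at a time, to the right end of $\uw$. Under $\bV$ this becomes the adjunction for $-\otimes_{R^\vee}B_s^\vee$. That adjunction and its inverse preserve the morphisms of ${}^I\sH^\vee$. So we may assume that $\uu$ is empty. Put $N(C)=\HOM_{\sF_I}(\one,C)$. We must show that $H(N(\wT_\uw))\to B_\uw^\vee$ is injective with image $(B_\uw^\vee)_{W_I}$.

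Use the costandard filtration of $\wT_\uw$ from~\S\ref{ss:tilting-proof}. A subquotient $\wP$ of type $z$ reduces to a twist of $\nabla_z$, and $\bV(\wP)$ is a shift of $R_z^\vee$, placed in $a=0$. Apply Proposition~\ref{prop:standard} with $J=\varnothing$, and then Lemma~\ref{lem:reduction}(1). If $z\notin W_I$, we find that $N(\wP)$ is acyclic. If $z\in W_I$, then $\nabla_z\cong R\la\ell(z)\ra$ in $\sD_{I,\varnothing}$, and we find that $N(\wP)\to\bV(\wP)$ is a quasi-isomorphism.

All cohomology lies in $a=0$, so the long exact sequences of the filtration break into short ones. By the snake lemma, $H(N(\wT_\uw))\to B_\uw^\vee$ is injective with free cokernel. It therefore suffices to determine the image after inverting the coroots.

After this localization the second factors of $\wT_\uw$ are graded by $W$, and the differential and the filtration respect that grading. The summand of degree $z$ is filtered by the localized subquotients of type $z$. By the second paragraph, the localized image is $\bigoplus_{z\in W_I}(B_\uw^\vee)^z$, as required.
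\end{proof}

\subsection{Tilting objects and dual parity objects}
Let $\sT_{I,J}\subset\sD_{I,J}$ be the full additive subcategory of finite sums of the $T_\uw\la n\ra$. By Propositions~\ref{prop:standard} and~\ref{prop:tilting},
\begin{equation}\label{eq:pure}
\Hom(T_\uu,T_\uw\{a\}\la b\ra)=0\quad\text{for }a\ne0,
\end{equation}
and $\bigoplus_b\Hom(T_\uu,T_\uw\la b\ra)$ is free of rank $\sum_xq_\uu^xq_\uw^x$.

\begin{prop}\label{prop:additive}
There is an equivalence $\nu\colon\sP^\vee_{I,J}\simto\sT_{I,J}$ with $\nu(B_\uw^\vee)=T_\uw$ and $\nu\circ\{1\}\cong\la1\ra\circ\nu$.
\end{prop}
\begin{proof}
For $J=\varnothing$, apply $-\otimes_{R^\vee}\bk$ to Proposition~\ref{prop:V}, and use~\eqref{eq:pure} and Lemma~\ref{lem:reduction}(2).

In general, consider the composite $\sP^\vee_{I,\varnothing}\simto\sT_{I,\varnothing}\to\sT_{I,J}$. An expression that ends in a letter of $J$ has no right admissible subexpression, so its tilting object vanishes in $\sD_{I,J}$. Hence the composite factors through a functor $\nu$ on $\sP^\vee_{I,J}$. On graded Homs, $\nu$ is a map between free $\bk$-modules of the same finite rank $\sum_xq_\uu^xq_\uw^x$. So it suffices to prove that $\sT_{I,\varnothing}\to\sT_{I,J}$ is full.

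Take the standard filtration of $T_\uu$ and the costandard filtration of $T_\uw$ from Proposition~\ref{prop:tilting}(2), and let $C$ and $D$ be terms of them. In both $\sD_{I,\varnothing}$ and $\sD_{I,J}$, the module $\Hom(C,D\{a\}\la b\ra)$ vanishes for $a\neq0$. The long exact sequences of the filtrations thus break into short ones, and it suffices to show that
\[
\Hom_{\sD_{I,\varnothing}}(C,D\la b\ra)\to\Hom_{\sD_{I,J}}(C,D\la b\ra)
\]
is onto. This is trivial if $C$ or $D$ vanishes in $\sD_{I,J}$. Otherwise they are twists of $\Delta_z$ and $\nabla_{z'}$ with $z,z'\in W^J$. Already in $\sD_{I,\varnothing}$, these are twists of $\Delta_x$ and $\nabla_{x'}$ with $x,x'\in\Lambda$. The target is then zero or is generated by $\can_x$, which comes from the source.
\end{proof}

\subsection{Proof of the main result}\label{ss:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\sD=\sD_{I,J}$. Let $\sD_{<n}$ be the triangulated subcategory generated by the shifts of the $B_\uw$ with $\uw$ of length less than $n$. We claim that it is also generated by the shifts of any one of the following families:
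\begin{itemize}
\item the $T_\uw$ with $\uw$ of length less than $n$;
\item the $\Delta_x$ with $x\in\Lambda$ and $\ell(x)<n$;
\item the $\nabla_x$ with $x\in\Lambda$ and $\ell(x)<n$.
\end{itemize}
This follows by induction on $n$. Indeed, by~\eqref{eq:branch} and Propositions~\ref{prop:standard}(1) and~\ref{prop:tilting}(1), each $B_\uw$ and $T_\uw$ in question is generated by the second family and by the third. Conversely, for a reduced expression $\ux$ of $x\in\Lambda$, the four maps
\begin{equation}\label{eq:top}
\Delta_x\to B_\ux\to\nabla_x,\qquad \Delta_x\to T_\ux\to\nabla_x
\end{equation}
have cones in $\sD_{<\ell(x)}$. By Proposition~\ref{prop:standard}(2), $\Delta_x$ is left orthogonal and $\nabla_x$ is right orthogonal to $\sD_{<\ell(x)}$.

Let $\mathcal A$ be the full dg subcategory of complexes on the objects of $\sT_{I,J}$. Since $[i]=\{i\}\la i\ra$, equation~\eqref{eq:pure} shows that its Hom complexes have cohomology only in degree $0$. So $\mathcal A\leftarrow\tau_{\le0}\mathcal A\to H^0\mathcal A$ are quasi-equivalences, and they commute with $\la1\ra$. Passing to pretriangulated hulls gives a fully faithful triangulated functor $\Kb\sT_{I,J}\to\sD$ that extends the inclusion and commutes with $\la1\ra$. By the claim it is an equivalence. Define $\kappa$ to be the inverse of
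\[
\sD^\vee_{I,J}=\Kb\sP^\vee_{I,J}\xrightarrow{\ \Kb\nu\ }\Kb\sT_{I,J}\simto\sD .
\]
Then $\kappa(T_\uw)\cong B_\uw^\vee$ and $\kappa\circ\la1\ra\cong\{1\}\circ\kappa$. As $\kappa$ commutes with $[1]$, also $\kappa\circ\{1\}\cong\la1\ra\circ\kappa$.

By the claim, $\kappa(\sD_{<n})=\sD^\vee_{<n}$. Up to isomorphism, there is only one map to $B_\ux^\vee$ whose cone lies in $\sD^\vee_{<\ell(x)}$ and whose source is left orthogonal to $\sD^\vee_{<\ell(x)}$. So~\eqref{eq:top} and its mirror image give $\kappa(\Delta_x)\cong\Delta_x^\vee$, and dually $\kappa(\nabla_x)\cong\nabla_x^\vee$. Proposition~\ref{prop:standard}(3) now shows that $\kappa(B_\uw)$ is tilting.

Finally, let $\bk$ be a field, and pass to idempotent completions. Suppose that $X$ sits in a triangle $\Delta_x\to X\to X_1$ with $X_1\in\sD_{<\ell(x)}$. In the Verdier quotient by $\sD_{<\ell(x)}$, its endomorphism ring is $\Hom(\Delta_x,\nabla_x)=\bk$. So exactly one indecomposable summand of $X$ survives there. Call it the top of $X$. The objects $\cE_x$ and $\cT_x$ are the tops of $B_\ux$ and $T_\ux$, and we obtain $\kappa(\cT_x)\cong\cE_x^\vee$.

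Any two \emph{tilting} objects $X,X'$ with such triangles have isomorphic tops. Indeed, $\Hom(X_1,\nabla_y\{a\}\la b\ra)$ is zero for $y=x$, and equals $\Hom(X,\nabla_y\{a\}\la b\ra)$ for $y\neq x$. It therefore vanishes for $a\ne0$, and so $\Hom(X_1[-1],X')=0$. Thus $\Delta_x\to X'$ extends to a map $X\to X'$, and symmetrically there is a map $X'\to X$. Their components between the tops are invertible in the Verdier quotient. The two composites are then non-nilpotent elements of finite-dimensional local rings, so they are invertible.

This shows that $\cT_x$, and by duality $\cE_x$, does not depend on $\ux$. Applied in $\sD^\vee_{I,J}$ to $\kappa(B_\ux)$ and $T_\ux^\vee$, it gives $\kappa(\cE_x)\cong\cT_x^\vee$.
\end{proof}

\subsection{The monoidal version}
Call an object of $\sM$ \emph{free-monodromic} if its second factors are free over $R^\vee\otimes_\bk R^\vee$. Such objects are stable under $\star$ with any object of $\sM$, on either side. Let $\FM$ be their homotopy category, with morphisms of bidegree $(0,0)$. An example is the Koszul factorization
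\[
\begin{gathered}
\bK=\bigoplus\nolimits_pR\{p\}\boxtimes(R^\vee\otimes\wedge^p\fh\otimes R^\vee),\\
d=\sum\nolimits_i\bigl(1\otimes((\xi_i^\vee)^l-(\xi_i^\vee)^r)\,\iota_i+\xi_i\otimes(\xi_i^\vee\wedge-)\bigr),
\end{gathered}
\]
where $\wedge^p\fh$ has degree $p$ and $\iota_i$ is contraction with $\xi_i$. It has a closed augmentation $\bK\to\one$. The quotient $\sH\to\sP_{S,\varnothing}$ is monoidal, so $\bV$ also defines a monoidal functor from $\sM$ to complexes of $R^\vee$-bimodules.

\begin{thm}\label{thm:monoidal}
The category $(\FM,\star)$ is monoidal with unit $\bK$. Let $\widehat\sT\subset\FM$ be the full monoidal subcategory generated by the objects $\bK\star\wT_s$ under sums and twists. Then $H\circ\bV$ induces a monoidal equivalence $\widehat\sT\simto\sH^\vee$ that sends $\bK\star\wT_s$ to $B_s^\vee$ and $\la1\ra$ to $\{1\}$.
\end{thm}
\begin{proof}
Suppose that a complex has a finite auxiliary grading in which $d=d_{-1}+d_0+d_1$. If $d_{-1}$ is exact, then the complex is acyclic, since we can repeatedly remove the lowest component of a cycle by subtracting a boundary. We apply this twice, to the grading by exterior degree.

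First let $P$ be free-monodromic and $C\in\sM$. The map $\HOM(P,\bK\star C)\to\HOM(P,C)$ is onto. On its kernel, $d_{-1}$ comes from the Koszul resolutions of the second factors of $C$, and it is exact because those of $P$ are free. So the map is a quasi-isomorphism, and the same holds for $C\star\bK\to C$. By Yoneda's lemma, $\bK\star P\to P$ and $P\star\bK\to P$ are homotopy equivalences. They are induced by a morphism to the unit of $\sM$, so they satisfy the triangle axiom. This proves the first assertion. It also shows that the product of the $\bK\star\wT_{s_i}$ is homotopy equivalent to $\bK\star\wT_\uw$.

Next consider the maps
\[
\HOM_\sM(\bK\star\wT_\uu,\bK\star\wT_\uw)\to\HOM_\sM(\bK\star\wT_\uu,\wT_\uw)\to\HOM_{\sF_\varnothing}(\wT_\uu,\wT_\uw).
\]
The first is a quasi-isomorphism by the previous paragraph. The middle term is a sum of modules $\wedge\fh^*\otimes\HOM_\sH(X,X')\otimes\HOM(M,M')$, where the last factor consists of right linear maps. The second map restricts to exterior degree $0$ and reduces modulo $\fm$. Here $d_{-1}$ is the Koszul differential of the left $R$-module $\HOM_\sH(X,X')$. That module is free, so $d_{-1}$ is exact on the kernel, and the second map is a quasi-isomorphism as well.

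The complex $\bV(\bK\star\wT_\uw)$ is the Koszul resolution of $B_\uw^\vee$, and the composite above is compatible with $H\circ\bV$. By Proposition~\ref{prop:V} for $I=\varnothing$, the functor $H\circ\bV$ is an equivalence from $\widehat\sT$ to $\sH^\vee$. It is monoidal by the K\"unneth formula, since each $B_\uw^\vee$ is free on both sides.
\end{proof}

The interchange law holds in $\FM$ by construction. We have not compared $\star$ with the convolution formulas of~\cite{AMRW1}, and none of our results depends on such a comparison.

\end{document}
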